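\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\ve}{\varepsilon}
\newcommand{\pom}{\partial\Omega}
\newcommand{\VMO}{\mathrm{VMO}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ext}{\mathrm{ext}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arccosh}{arccosh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The one-phase problem without the NTA condition]{The one-phase problem for harmonic measure without the NTA condition}
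\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^3$ be an Ahlfors regular domain whose Poisson kernel has logarithm in $\VMO$. We show that the outer unit normal is in $\VMO_\loc$ if and only if $\pom$ is a topological surface that coincides with the measure theoretic boundary. No NTA or flatness assumption is made, and neither of the two conditions can be dropped. In $\R^{n+1}$ we give sharp bounds for the set where the normal fails to be $\VMO$. For two-sided chord-arc domains its dimension is at most $n-3$.
\end{abstract}

\maketitle

\section{Introduction}

The one-phase problem for harmonic measure asks how much of the regularity of the Poisson kernel $h$ of a domain $\Omega$ is inherited by the boundary. For sufficiently flat domains and H\"older continuous $\log h$, the answer goes back to Alt and Caffarelli \cite{AC}. Below the continuous threshold it is due to Kenig and Toro. We write $\sigma$ for the surface measure and $\vec n$ for the outer unit normal.

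\begin{theorema}[\cite{KT}]
Let $\Omega\subset\R^{n+1}$ be a $\delta$-Reifenberg flat chord-arc domain, with $\delta$ small. If $\log h\in\VMO(\sigma)$, then $\vec n\in\VMO_\loc(\sigma)$.
\end{theorema}

A conical example in $\R^3$ from \cite[Section 2.7]{AC} shows that flatness cannot simply be omitted. Azzam, Mourgoglou and Tolsa replaced it by a quantitative connectivity condition on both sides of the boundary.

\begin{theoremb}[\cite{AMT}]
If $\Omega\subset\R^3$ is a two-sided chord-arc domain and $\log h\in\VMO(\sigma)$, then $\vec n\in\VMO(\sigma)$. This is false in $\R^{n+1}$ for $n\geq3$, by an example of Hong \cite{Hong}.
\end{theoremb}

When the Poisson kernels of both $\Omega$ and its exterior have logarithm in $\VMO$, the NTA conditions were removed by Bortz and Hofmann \cite{BH} and by Bortz, Engelstein, Goering, Toro and Zhao \cite{BEGTZ}. For a single kernel we know of no improvement of Theorem B, and of no bound for the set where its conclusion fails in higher dimensions.

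In this paper we assume only that $\Omega$ is an \emph{Ahlfors regular domain}: its boundary is AD-regular and $\vec n$ exists $\sigma$-a.e. The pole of $h$ may be finite or infinite. Let $\Sigma$ be the closed set of points of $\pom$ near which $\vec n$ is not $\VMO$, and let $\partial_*\Omega$ be the measure theoretic boundary. Precise definitions are in Section \ref{s:prel}. In $\R^3$ we obtain a characterization.

\begin{theorem}\label{t:3d}
Let $\Omega\subset\R^3$ be an Ahlfors regular domain with $\log h\in\VMO(\sigma)$. Then every point of $\Sigma\cap\partial_*\Omega$ is isolated in $\Sigma$ and is a local cut point of $\pom$. Moreover, the following are equivalent:
\begin{itemize}
\item[(a)] $\vec n\in\VMO_\loc(\sigma)$.
\item[(b)] $\partial_*\Omega=\pom$ and $\pom$ is a topological surface.
\item[(c)] $\partial_*\Omega=\pom$ and $\pom$ has no local cut points.
\end{itemize}
\end{theorem}

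The conditions in (b) and (c) are purely qualitative. In all dimensions we have the following.

\begin{theorem}\label{t:dim}
Let $\Omega\subset\R^{n+1}$, $n\geq2$, be an Ahlfors regular domain with $\log h\in\VMO(\sigma)$.
\begin{itemize}
\item[(a)] $\sigma(\Sigma)=0$, and $\pom$ is vanishing Reifenberg flat near each point of $\pom\setminus\Sigma$.
\item[(b)] The points of $\Sigma$ at which $\Omega^c$ has positive lower Lebesgue density form a set of Hausdorff dimension at most $n-2$. If $\Omega$ has exterior corkscrews, then bounded subsets of $\Sigma$ have upper Minkowski dimension at most $n-2$.
\item[(c)] Suppose that $\Omega$ has exterior corkscrews and exterior Harnack chains. If $n=2$, then $\vec n\in\VMO(\sigma)$. If $n=3$, then $\Sigma$ is locally finite. If $n\geq4$, then bounded subsets of $\Sigma$ have upper Minkowski dimension at most $n-3$.
\end{itemize}
\end{theorem}

Part (c) contains the positive half of Theorem B, with no NTA assumption on $\Omega$ itself. All the bounds are sharp. The product of the Alt--Caffarelli cone with $\R^{n-2}$ has $h\equiv1$, exterior corkscrews, and $\Sigma=\{0\}\times\R^{n-2}$. The product of Hong's cone with $\R^{n-3}$ is two-sided chord-arc, with $h\equiv1$ and $\Sigma=\{0\}\times\R^{n-3}$ (see \cite[Section 10]{AMT}). For (a), see Remark \ref{r:null}.

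The Alt--Caffarelli cone also shows that the topological condition in Theorem \ref{t:3d} cannot be dropped. One might hope that this condition suffices by itself, so that Theorem B would hold for all Ahlfors regular Jordan domains. This is false.

\begin{theorem}\label{t:ex}
There is a bounded Ahlfors regular domain in $\R^3$, with boundary homeomorphic to $\bS^2$ and smooth except at one point, such that $\log h\in\VMO(\sigma)$ and $\vec n\notin\VMO(\sigma)$.
\end{theorem}

For $n\geq3$, Hong's cone shows that (c) of Theorem \ref{t:3d} does not imply (a). We do not decide whether (b), with ``manifold'' in place of ``surface'', implies (a) in those dimensions.

We use the pseudo-blow-ups of \cite{KT} and, as in \cite{AMT}, the monotonicity formula of Weiss \cite{W}. Those of \cite{KT,AMT} are identified through gradient estimates that rely on the NTA condition. We use instead a Rellich identity valid in any Ahlfors regular domain. It shows that the blow-ups are variational solutions of the kind studied by Kriventsov and Weiss \cite{KW}.

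The main difficulty is that $\VMO$ gives no rate. The Weiss energy of $\Omega$ is monotone only up to errors that need not be summable, so it could drift upwards as the scale decreases, and blow-ups at a point need not be cones. We show that it cannot cross a value that is not the density of a cone. By Sard's theorem, almost no value is the density of a cone with smooth link. This avoids any classification of cones, of which there are infinitely many even in $\R^3$ \cite{HKM}.

\section{Preliminaries}\label{s:prel}

We write $a\lesssim b$ if $a\leq Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. Throughout, $\Omega\subset\R^{n+1}$ is a domain, $n\geq2$, $\sigma=\HH^n|_{\pom}$, and $\Omega_\ext=\R^{n+1}\setminus\overline\Omega$.

\begin{definition}
The set $\partial_*\Omega$ consists of the points where both $\Omega$ and $\Omega^c$ have positive upper Lebesgue density. We call $\Omega$ \emph{Ahlfors regular} if $\sigma(\pom\setminus\partial_*\Omega)=0$ and $\sigma$ is AD-regular, that is, $\sigma(B(x,r))\approx r^n$ for $x\in\pom$ and $0<r\leq\diam\pom$.
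\end{definition}

By the theorems of Federer and De Giorgi (see \cite{M}), such a domain has locally finite perimeter, $\nabla\chi_\Omega=-\vec n\,\sigma$, and $\sigma$-a.e.\ $x$ lies in the reduced boundary. At such $x$ the dilations of $\Omega$ converge in $L^1_\loc$ to $\{z\cdot\vec n(x)<0\}$, and those of $\sigma$ converge weakly to $\HH^n|_{\vec n(x)^\perp}$.

\begin{definition}
A function $f$ is $\VMO$ on a set $V\subset\pom$ if
\[
\lim_{r\to0}\,\sup_{x\in V}\fint_{B(x,r)}\Big|f-\fint_{B(x,r)}f\,d\sigma\Big|^2d\sigma=0.
\]
We write $f\in\VMO(\sigma)$ if this holds for $V=\pom$, and $f\in\VMO_\loc(\sigma)$ if it holds for all bounded $V$. The boundary is \emph{vanishing Reifenberg flat} on $V$ if, uniformly for $x\in V$, it is $o(r)$-close in $B(x,r)$ to a hyperplane in Hausdorff distance as $r\to0$. ``Near $x$'' means on some neighborhood of $x$ in $\pom$. A point $x\in\pom$ is a \emph{local cut point} if $V\setminus\{x\}$ is disconnected for every sufficiently small neighborhood $V$ of $x$ in $\pom$.
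\end{definition}

\begin{definition}
$\Omega$ has \emph{exterior corkscrews} if there are $c,r_0>0$ such that $B(x,r)\cap\Omega_\ext$ contains a ball of radius $cr$ whenever $x\in\pom$ and $r<r_0$. It has \emph{exterior Harnack chains} if any two points of $\Omega_\ext$ at distance at least $r$ from $\pom$ and at most $\Lambda r$ from each other can be joined by a chain of at most $C(\Lambda)$ consecutively intersecting balls in $\Omega_\ext$, each with diameter comparable to its distance to $\pom$.
\end{definition}

Let $u$ be the Green function of $\Omega$, extended by zero. By a Green function with pole at infinity we mean any positive harmonic function in $\Omega$ vanishing continuously on $\pom$. In either case $u$ is continuous and subharmonic away from the pole, and there $\Delta u=\omega$ is the harmonic measure. Until the end of Section \ref{s:dim} we assume that $\Omega$ is Ahlfors regular and that $\omega=h\sigma$ with $\log h\in\VMO(\sigma)$. All radii in $\Omega$ are small compared with $\diam\pom$ and with the distance from the pole to $\pom$.

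If $f\geq0$ is continuous and subharmonic near $\overline{B(x,2r)}$, with $f(x)=0$ and $\nu=\Delta f$, then Jensen's formula and the mean value inequality give
\begin{equation}\label{e:jensen}
r^{1-n}\nu(B(x,r/2))\lesssim\sup_{B(x,r)}f\lesssim\int_0^{2r}\frac{\nu(B(x,t))}{t^n}\,dt.
\end{equation}

For $x\in\pom$, let $c(x,r)$ be the mean of $h$ with respect to the measure $(r-|y-x|)_+\,d\sigma(y)$. It is continuous in $(x,r)$. Set $\Omega_{x,r}=(\Omega-x)/r$, denote by $\chi_{x,r}$ its indicator function and by $\sigma_{x,r}$ its surface measure, and put
\[
u_{x,r}(z)=\frac{u(x+rz)}{r\,c(x,r)},\qquad h_{x,r}(z)=\frac{h(x+rz)}{c(x,r)}.
\]
Then $\Delta u_{x,r}=h_{x,r}\sigma_{x,r}$.

\begin{lemma}\label{l:est}
Fix $R\geq1$. As $r\to0$, the following hold uniformly in $x\in\pom$.
\begin{itemize}
\item[(a)] $\int_{B(0,R)}|h_{x,r}-1|^2\,d\sigma_{x,r}\to0$.
\item[(b)] $c(y,s)/c(x,r)\to1$, uniformly for $y\in\pom\cap B(x,Rr)$ and $r/R\leq s\leq Rr$.
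\item[(c)] $u_{x,r}$ stays bounded in $C^{3/4}(B(0,R))$ and in $W^{1,3}(B(0,R))$.
\end{itemize}
\end{lemma}

\begin{proof}
For a ball $B$ centered on $\pom$, let $c_B=\exp\fint_B\log h\,d\sigma$. By the John--Nirenberg inequality, $\fint_B|h/c_B-1|^2d\sigma\to0$ uniformly as the radius tends to $0$. Taking $B=B(x,2Rr)$ and using AD-regularity, we get (b) and (a).

By (b), $c(y,s')\leq2^{1/4}c(y,s)$ whenever $s$ is small and $s/2\leq s'\leq s$. Iterating,
\[
\omega(B(y,s))\lesssim_R c(x,r)\,(r/s)^{1/4}s^n\qquad\text{for }y\in\pom\cap B(x,4Rr),\ s\leq8Rr.
\]
Let $d=\dist(\cdot,\pom_{x,r})$. By \eqref{e:jensen} and interior estimates, $u_{x,r}\lesssim_R d^{3/4}$ and $|\nabla u_{x,r}|\lesssim_R d^{-1/4}$ in $B(0,R)$. AD-regularity gives $|\{d<t\}\cap B(0,R)|\lesssim_R t$, so the integral of $d^{-3/4}$ over $B(0,R)$ is bounded. This proves (c).
\end{proof}

In particular, $h\in L^2_\loc(\sigma)$, and $u\in W^{1,2}_\loc$ away from the pole.

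\section{A Rellich identity for the Green function}

\begin{propo}\label{p:rellich}
For every smooth vector field $\phi$ with compact support away from the pole,
\[
\int\big(|\nabla u|^2\dv\phi-2\nabla u\cdot D\phi\,\nabla u\big)\,dz=-\int h^2\,\phi\cdot\vec n\,d\sigma.
\]
\end{propo}

\begin{proof}
Let $\eta\geq0$ be a radial mollifier supported in $B(0,1)$, and let $u_\ve=\eta_\ve*u$. Integration by parts gives
\begin{equation}\label{e:moll}
\begin{split}
\int\big(|\nabla u_\ve|^2\dv\phi-2\nabla u_\ve\cdot D\phi\,\nabla u_\ve\big)\,dz
&=2\int\Delta u_\ve\,\phi\cdot\nabla u_\ve\,dz\\
&=2\int\eta_\ve*(\phi\cdot\nabla u_\ve)\,h\,d\sigma.
\end{split}
\end{equation}
The left side converges to the left side of the desired identity. Let $Mh(x)=\sup_{t<t_0}t^{-n}\omega(B(x,t))$, with $t_0$ small. Then $Mh\in L^2_\loc(\sigma)$. By \eqref{e:jensen},
\[
\sup_{B(x,\ve)}|\nabla u_\ve|\lesssim\ve^{-1}\sup_{B(x,2\ve)}u\lesssim Mh(x)\qquad\text{for }x\in\pom.
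\]
So dominated convergence applies to the last integral in \eqref{e:moll}.

Let $x$ be a reduced boundary point and a Lebesgue point of $h$, with $Mh(x)<\infty$. The subharmonic functions $u(x+\ve z)/\ve$ are locally uniformly bounded, hence precompact in $L^1_\loc$. Any limit $f$ as $\ve\to0$ vanishes a.e.\ on $\{z\cdot\vec n(x)>0\}$ and satisfies $\Delta f=h(x)\HH^n|_{\vec n(x)^\perp}$. Thus $f-h(x)(-z\cdot\vec n(x))_+$ is harmonic in $\R^{n+1}$ and vanishes in a half-space, so it is zero. Since $\eta*\eta$ is radial,
\[
\eta_\ve*(\phi\cdot\nabla u_\ve)(x)\to\phi(x)\cdot\int(\eta*\eta)\nabla f\,dz=-\tfrac12h(x)\,\phi(x)\cdot\vec n(x).\qedhere
\]
\end{proof}

\section{Pseudo-blow-ups are variational solutions}

\begin{propo}\label{p:blowup}
Let $x_i\in\pom$ and $r_i\to0$. Along a subsequence,
\begin{itemize}
\item $u_{x_i,r_i}\to v$ locally uniformly and in $W^{1,2}_\loc$,
\item $\chi_{x_i,r_i}\to\chi$ in $L^1_\loc$,
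\item $\pom_{x_i,r_i}\to F$ locally in Hausdorff distance, and $\sigma_{x_i,r_i}\rightharpoonup\mu$.
\end{itemize}
The measure $\mu$ is AD-regular, $\Delta v=\mu$, and $\operatorname{supp}\mu=F=\partial\{v>0\}\ni0$. The function $v$ is Lipschitz. The function $\chi$ takes the values $0$ and $1$, is locally constant off $F$, and equals $1$ where $v>0$. Finally, for all $\phi\in C_c^\infty(\R^{n+1};\R^{n+1})$,
\begin{equation}\label{e:stat}
\int\big((|\nabla v|^2+\chi)\dv\phi-2\nabla v\cdot D\phi\,\nabla v\big)\,dz=0.
\end{equation}
\end{propo}

\begin{proof}
Abbreviate the subscript $x_i,r_i$ by $i$. We may assume that $\pom_i\to F$, $\sigma_i\rightharpoonup\mu$ and, by Lemma \ref{l:est}(c), that $u_i\to v$ locally uniformly. Then $\mu$ is AD-regular at all scales with support $F$, so $|F|=0$. Also, $v=0$ on $F$.

On a ball whose closure misses $F$, for large $i$, the function $\chi_i$ is constant and $u_i$ is harmonic. So, along a subsequence, $\chi_i$ and $\nabla u_i$ converge locally uniformly off $F$. The $L^3$ bound then gives $\nabla u_i\to\nabla v$ in $L^2_\loc$.

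Lemma \ref{l:est}(a) gives $\Delta v=\mu$. By \eqref{e:jensen}, $\sup_{B(y,s)}v\approx s$ for $y\in F$ and $s>0$. Hence $v$ is Lipschitz and $F=\partial\{v>0\}$.

By Proposition \ref{p:rellich} and the Gauss--Green formula, the integral in \eqref{e:stat} for $(u_i,\chi_i)$ equals $\int(1-h_i^2)\,\phi\cdot\vec n_i\,d\sigma_i$. This tends to $0$ by Lemma \ref{l:est}(a).
\end{proof}

We call $(v,\chi)$ a \emph{blow-up} of $\Omega$, and a \emph{tangent at $x$} if $x_i\equiv x$. Often we write just $v$. Let $\BB$ be the set of all blow-ups, with the metrizable convergence of $v$, $\chi$ and $F$ described above. A diagonal argument shows that $\BB$ is compact, and so is the set of tangents at a point. By Lemma \ref{l:est}(b), $\BB$ is invariant under the rescalings
\[
(v,\chi)\mapsto\big(v(y+s\,\cdot)/s,\ \chi(y+s\,\cdot)\big),\qquad y\in F,\ s>0.
\]

The normalized Weiss energy is
\[
W_v(y,s)=\fint_{B(y,s)}(|\nabla v|^2+\chi)\,dz-\frac1{s\,|B(y,s)|}\int_{\partial B(y,s)}v^2\,d\HH^n.
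\]
Testing \eqref{e:stat} with radial fields and using $v\Delta v=0$, one obtains the formula of Weiss \cite{W} (see also \cite{KW}): for $y\in F$ and $s<t$,
\begin{equation}\label{e:weiss}
W_v(y,t)-W_v(y,s)=\frac2{|B(0,1)|}\int_{s<|z-y|<t}\frac{(\nabla v\cdot(z-y)-v)^2}{|z-y|^{n+3}}\,dz.
\end{equation}

We call $v\in\BB$ a \emph{cone} if it is homogeneous of degree one, or equivalently if $W_v(0,\cdot)$ is constant. Then $F$ and $\chi$ are dilation invariant. Since $\int_{B(0,1)}|\nabla v|^2=\int_{\bS^n}v^2$, the constant equals $\fint_{B(0,1)}\chi$. We call it the \emph{density} of the cone.

For any $v\in\BB$ and $y\in F$, the limits of the rescalings as $s\to0$ (\emph{tangent cones}) and as $s\to\infty$ (\emph{blow-downs}) are cones in $\BB$. Their densities are $W_v(y,0^+)$ and $W_v(y,\infty)$, respectively. Blow-downs do not depend on $y$, so we write $W_v(\infty)$ for the latter.

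Finally, let $w(x,r)$ be the Weiss energy of $(u_{x,r},\chi_{x,r})$ in $B(0,1)$. It is continuous in $x\in\pom$. Suppose that $(x_i,r_i)$ generates $v$, that $y_i\in\pom_{x_i,r_i}$ tends to $y$, and that $s_i\to s\in(0,\infty)$. Then Proposition \ref{p:blowup} and Lemma \ref{l:est}(b) give
\begin{equation}\label{e:wconv}
w(x_i+r_iy_i,\,r_is_i)\to W_v(y,s).
\end{equation}

\section{Cones and flat solutions}

A blow-up is \emph{flat} if $v=(z\cdot e)_+$ and $\chi=\chi_{\{z\cdot e>0\}}$ for a unit vector $e$. The arguments of this section are standard for the Bernoulli problem; compare \cite{W,KW} and the introduction of \cite{FTZ}.

We use the spherical Faber--Krahn inequality and its equality case \cite{BZ}: if $f\geq0$ is a nonzero Lipschitz function on $\bS^n$ with $\int|\nabla f|^2\leq n\int f^2$, then $\{f>0\}$ has at least half the measure of $\bS^n$, and exactly half only if $f=\alpha(z\cdot e)_+$.

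\begin{lemma}\label{l:cones}
Let $v\in\BB$ be a cone with density $\theta$. Then $1/2\leq\theta\leq1$. If $\theta<1$, then $\{v>0\}$ is connected, and each of the following implies that $v$ is flat:
\begin{itemize}
\item[(a)] $\theta=1/2$;
\item[(b)] $\{v>0\}$ contains, or is contained in, a half-space $\{z\cdot e>0\}$;
\item[(c)] $v$ is invariant under translations along an $(n-1)$-dimensional subspace.
\end{itemize}
\end{lemma}

\begin{proof}
On each component of $D=\{v>0\}\cap\bS^n$ we have $\Delta_{\bS^n}v+nv=0$, with zero boundary values. So each component has at least half the measure of the sphere. This proves the first assertions.

If $\theta=1/2$, or if $D$ lies in a hemisphere, the equality case gives $v=\alpha(z\cdot e)_+$. Suppose that $D$ contains the hemisphere $\{z\cdot e>0\}$. The measure $(\Delta_{\bS^n}+n)v$ is supported where $(z\cdot e)_+=0$. Pairing the two and integrating by parts, we find that $v$ has zero integral over the equator. Hence $v$ vanishes there, and the connected set $D$ is the hemisphere. In case (c), $v$ is determined by a function on a circle that solves $v''+v=0$ where it is positive, so $\{v>0\}$ is again a half-space.

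Thus $v=\alpha(z\cdot e)_+$ in all cases. Since $\theta<1$, we have $\chi=0$ on $\{z\cdot e<0\}$. Then \eqref{e:stat} gives $\alpha=1$.
\end{proof}

Consequently $1/2\leq W_v\leq1$ for all $v\in\BB$, and $w(x,r)$ is uniformly bounded for small $r$.

A continuous function $v\geq0$, harmonic in $\{v>0\}$, is a \emph{viscosity solution} of the one-phase problem if $|\nabla\varphi(y)|\leq1$ (respectively $\geq1$) whenever $\varphi\in C^2$ and $\varphi_+$ touches $v$ from below (respectively above) at $y\in\partial\{v>0\}$. We use the theorem of De Silva \cite{DS}: there is $\bar\ve(n)>0$ such that if $v$ is a viscosity solution, $0\in\partial\{v>0\}$, and
\begin{equation}\label{e:flat}
(z\cdot e-\bar\ve)_+\leq v\leq(z\cdot e+\bar\ve)_+\quad\text{in }B(0,1),
\end{equation}
then in $B(0,1/2)$ the set $\{v>0\}$ is the region above a graph with $C^{1,\alpha}$ norm at most $C(n)$. There $v$ is a classical solution, and the graph is smooth \cite{KN}.

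\begin{lemma}\label{l:visc}
If $v\in\BB$ and $W_v(\infty)<1$, then $v$ is a viscosity solution. Moreover, \eqref{e:flat} holds for all elements of $\BB$ close enough to a flat one.
\end{lemma}

\begin{proof}
Suppose that $\varphi_+$ touches $v$ at $y\in F$. A tangent cone at $y$ has density less than $1$, and lies above or below $(\nabla\varphi(y)\cdot z)_+$. We may assume that $\nabla\varphi(y)\neq0$, since otherwise the condition from below is trivial and contact from above would force the cone to vanish. By Lemma \ref{l:cones}(b) the cone is flat, which gives the required inequality.

If $v_j\in\BB$ tends to $(z\cdot e)_+$, then for large $j$ we have $\chi_j=0$, and so $v_j=0$, on $B(0,1)\cap\{z\cdot e\leq-\bar\ve/2\}$. Together with uniform convergence, this gives \eqref{e:flat}.
\end{proof}

In particular, suppose that $W_v(\infty)<1$ and that some tangent cone at $y\in F$ is flat. Then near $y$ the set $F$ is a smooth hypersurface, $v>0$ on one side, $\chi=0$ on the other, and $|\nabla v|=1$ on $F$. We call such $y$ a \emph{smooth point}.

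\begin{lemma}\label{l:gap}
There is $\theta_0\in(1/2,1)$ such that every $v\in\BB$ with $W_v(\infty)\leq\theta_0$ is flat.
\end{lemma}

\begin{proof}
Otherwise there are nonflat $v_j$ with $W_{v_j}(\infty)\to1/2$. For any $s_j>0$, every limit of $v_j(s_j\,\cdot)/s_j$ has $W\equiv1/2$, so it is flat. Hence, for large $j$, all dilations of $v_j$ satisfy \eqref{e:flat} in some direction. By De Silva's theorem, the normal to $F_j$ has $C^\alpha$ seminorm at most $Cs^{-\alpha}$ in $B(0,s/2)$, for every $s>0$. So $F_j$ is a hyperplane, and $v_j$ is linear on one side and zero on the other. By Lemma \ref{l:cones}(b), $v_j$ is flat, a contradiction.
\end{proof}

\section{The regular set}

The next lemma is our substitute for the monotonicity of $w$.

\begin{lemma}\label{l:barrier}
Suppose that $\theta$ is not the density of any cone in $\BB$. Then there is $r_\theta>0$ with the following property. If $w(x,r)<\theta$ for some $r<r_\theta$, then $x$ has a neighborhood $V$ in $\pom$ such that every blow-up with centers $x_i\in V$ satisfies $W_v(\infty)\leq\theta$.
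\end{lemma}

\begin{proof}
There is $\lambda\in(0,1)$ such that, for $v\in\BB$,
\[
W_v(0,1)\leq\theta\quad\Longrightarrow\quad W_v(0,\lambda)<\theta.
\]
Otherwise we find $v_j$ with $W_{v_j}(0,\cdot)\equiv\theta$ on $[j^{-2},1]$, and a limit of $jv_j(\cdot/j)$ is a cone with density $\theta$.

By compactness and \eqref{e:wconv}, there is then $r_\theta>0$ such that $w(y,r)<\theta$ implies $w(y,\lambda r)<\theta$, for all $y\in\pom$ and $r<r_\theta$. Take $V=\{y:w(y,r)<\theta\}$, which is open. For $y\in V$ we have $w(y,\lambda^jr)<\theta$ for all $j\geq0$.

Given a blow-up with $x_i\in V$ and $R>0$, choose $j_i$ so that $\lambda^{j_i}r/r_i\in[R,R/\lambda]$. By \eqref{e:wconv}, $W_v(0,s)\leq\theta$ for some $s\geq R$. Now let $R\to\infty$.
\end{proof}

By Lemma \ref{l:gap}, this applies to $\theta=\theta_0$.

\begin{propo}\label{p:reg}
A point $x\in\pom$ lies outside $\Sigma$ if and only if $w(x,r)<\theta_0$ for some $r<r_{\theta_0}$. In this case $\Omega$ has Lebesgue density $1/2$ at $x$, and near $x$ the boundary is vanishing Reifenberg flat and a topological manifold. Moreover, $\Sigma$ contains no reduced boundary point.
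\end{propo}

\begin{proof}
Suppose that $w(x,r)<\theta_0$ with $r<r_{\theta_0}$. By Lemmas \ref{l:barrier} and \ref{l:gap}, all blow-ups with centers in a neighborhood $V$ of $x$ are flat. This gives the density $1/2$ and the vanishing Reifenberg flatness on $V$. By Reifenberg's topological disk theorem \cite{R}, $\pom$ is a manifold near $x$.

Along a sequence generating a flat blow-up $(z\cdot e)_+$, we have $\sigma_i\rightharpoonup\HH^n|_{e^\perp}$ and $\vec n_i\sigma_i=-\nabla\chi_i\rightharpoonup-e\,\HH^n|_{e^\perp}$. Therefore, for $\varphi\in C_c(\R^{n+1})$,
\begin{equation}\label{e:normal}
\int\varphi\,|\vec n_i+e|^2\,d\sigma_i=2\int\varphi\,(1+\vec n_i\cdot e)\,d\sigma_i\to0.
\end{equation}
Since every sequence with $x_i\in V$ and $r_i\to0$ has such a subsequence, $\vec n$ is $\VMO$ on $V$.

Conversely, suppose that $x\notin\Sigma$, and let $(v,\chi)$ be a tangent at $x$. Then $\nabla\chi=e\mu$ for some unit vector $e$. So $\chi$ is a monotone function of $z\cdot e$. Since $0\in\operatorname{supp}\mu$, it is the indicator of $\{z\cdot e>0\}$. If $x$ is a reduced boundary point, then $\chi$ also has this form. In both cases $W_v(0,0^+)=1/2$. By \eqref{e:wconv}, $w(x,r)<\theta_0$ for some arbitrarily small $r$.
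\end{proof}

\section{Cones with smooth link and their densities}

\begin{lemma}\label{l:3d}
Let $v\in\BB$ be a cone with density less than $1$ that depends only on $(z_1,z_2,z_3)$. Then $F\cap\bS^2$ consists of $m\geq1$ disjoint smooth closed curves, and $\{\chi=0\}\setminus F$ has exactly $m$ components. If $m=1$, then $v$ is flat.
\end{lemma}

\begin{proof}
A tangent cone at $y\in F\cap\bS^2$ is invariant along $y$ and along the last $n-2$ coordinates. It is flat by Lemma \ref{l:cones}(c), so $y$ is a smooth point. The resulting $m$ curves divide $\bS^2$ into $m+1$ regions. One of them is the connected set $D=\{v>0\}\cap\bS^2$. On the others $\chi=0$, because each is adjacent to a smooth point.

The case $m=1$ is contained in \cite{CJK} and \cite[Section 7]{AMT}. We give a short proof by Nitsche's method \cite{N}. Let $g$ be the metric of $\bS^2$. On the disk $D$, the tensor $Q=\nabla^2v+vg$ is trace free and satisfies the Codazzi equation. So $q=Q(\partial_\zeta,\partial_\zeta)$ is holomorphic in a conformal coordinate $|\zeta|<1$ for $D$. Differentiating $|\nabla v|=1$ along $\partial D$ shows that the mixed tangential-normal component of $Q$ vanishes there. Thus $\zeta^2q$ is real for $|\zeta|=1$. It is therefore constant, and equal to its value $0$ at $\zeta=0$.

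Since $Q$ is the restriction of the Euclidean Hessian of $v$, and $v$ is homogeneous, $v$ is linear on $\{v>0\}$. Now apply Lemma \ref{l:cones}(b).
\end{proof}

Set $k=n-3$ if $\Omega$ has exterior corkscrews and exterior Harnack chains, and $k=n-2$ otherwise.

\begin{lemma}\label{l:k}
A cone in $\BB$ with density less than $1$ that is invariant along a $(k+1)$-dimensional subspace is flat.
\end{lemma}

\begin{proof}
For $k=n-2$ this is Lemma \ref{l:cones}(c). Let $k=n-3$. Two points of $\{\chi=0\}\setminus F$ lie in the exterior of $\Omega_{x_i,r_i}$ for large $i$. They are joined there by a bounded number of balls that stay in a fixed compact set and uniformly away from the boundary. Passing to the limit, $\{\chi=0\}\setminus F$ is connected. So $m=1$ in Lemma \ref{l:3d}.
\end{proof}

Call a smooth connected domain $D\subsetneq\bS^n$ \emph{critical} if its first Dirichlet eigenvalue is $n$ and its first eigenfunction has constant normal derivative. The proof of the next lemma uses a finite dimensional reduction of the kind introduced by Simon \cite{S} and applied to one-phase cones in \cite{ESV}.

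\begin{lemma}\label{l:sard}
The volumes of the critical domains form a subset of $\R$ of measure zero.
\end{lemma}

\begin{proof}
The smooth domains of $\bS^n$ form a second countable space in the $C^3$ topology. So it suffices to consider domains near a fixed critical domain $D_0$. Let $\nu$ be its outer normal, $X=C^{2,1/2}(\partial D_0)$ and $Y=C^{1,1/2}(\partial D_0)$. For small $\xi\in X$, let $D_\xi$ be the domain bounded by the normal graph of $\xi$. Let $\lambda(\xi)$ be its first eigenvalue and $\psi_\xi>0$ its $L^2$-normalized eigenfunction. Let $N(\xi)\in Y$ be $|\nabla\psi_\xi|$ on $\partial D_\xi$, pulled back to $\partial D_0$.

The first eigenvalue is simple. After pulling back to $D_0$, Schauder theory and the implicit function theorem show that $\lambda$, $N$ and $|D_\xi|$ are $C^\infty$ maps of $\xi$ (see \cite{He}). Define
\[
G(\xi,\kappa)=\kappa N(\xi)-1\in Y,\qquad J(\xi,\kappa)=|D_\xi|+\kappa^2(\lambda(\xi)-n)\in\R.
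\]
Suppose that $D_\xi$ is critical and $\kappa=1/N(\xi)$. Then $G=0$, $J=|D_\xi|$ and $\partial_\kappa J=0$. By Hadamard's formula, the variation of $J$ under a normal velocity $V$ is $\int_{\partial D_\xi}(1-\kappa^2|\nabla\psi_\xi|^2)V=0$. So $dJ=0$.

We claim that $dN(0):X\to Y$ is Fredholm. Write $N_0=N(0)$, a positive constant. The shape derivative $\psi'$ in the direction $\xi$ is bounded in $C^{2,1/2}(\overline{D_0})$ by $C\|\xi\|_X$, and solves
\[
\Delta\psi'=-n\psi'-\lambda'\psi_0\ \text{ in }D_0,\qquad\psi'=N_0\xi\ \text{ on }\partial D_0.
\]
Also, $dN(0)\xi=-\partial_\nu\psi'-\xi\,\partial_\nu^2\psi_0$. The difference between $\psi'$ and the harmonic extension of $N_0\xi$ is bounded in $C^{4,1/2}$. Hence $dN(0)$ is a compact perturbation of $-N_0(\Lambda+I)$, where $\Lambda$ is the Dirichlet-to-Neumann map of $D_0$. By Schauder theory for the Robin problem, $\Lambda+I:X\to Y$ is an isomorphism. This proves the claim.

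Thus $dG(0,1/N_0)$ is Fredholm. Let $\Pi$ be a bounded projection onto its range. Near $(0,1/N_0)$, the set $\mathcal M=\{\Pi G=0\}$ is a finite dimensional $C^\infty$ manifold. Every critical domain near $D_0$ gives a critical point of $J|_{\mathcal M}$, and the critical value is its volume. Sard's theorem finishes the proof.
\end{proof}

\begin{propo}\label{p:isolated}
Suppose that $k=0$, that $x\in\Sigma$, and that $\Omega^c$ has positive upper density at $x$. Then there is $\theta\in[\theta_0,1)$ such that every tangent at $x$ is a cone with density $\theta$, and all points of its free boundary except $0$ are smooth. Moreover, $x$ is isolated in $\Sigma$.
\end{propo}

\begin{proof}
Let $v\in\BB$ be any cone with density less than $1$. Its tangent cones at $y\in F\setminus\{0\}$ are invariant along $y$, so they are flat by Lemma \ref{l:k}. Hence all such $y$ are smooth, $D=\{v>0\}\cap\bS^n$ is critical, and the density is $|D|/|\bS^n|$. By Lemma \ref{l:sard}, the densities of cones in $\BB$ form a null set.

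Suppose that $\liminf_{r\to0}w(x,r)<\limsup_{r\to0}w(x,r)$. Choose $\theta'$ strictly between them that is not the density of a cone. Lemma \ref{l:barrier} and \eqref{e:wconv} give $\limsup_{r\to0} w(x,r)\leq\theta'$, a contradiction. So $\theta=\lim_{r\to0}w(x,r)$ exists, and $\theta\geq\theta_0$ by Proposition \ref{p:reg}. Every tangent at $x$ has $W_v(0,\cdot)\equiv\theta$, so it is a cone with density $\theta$. It follows that $\Omega$ has Lebesgue density $\theta$ at $x$, whence $\theta<1$.

Finally, suppose that $x_i\in\Sigma\setminus\{x\}$ tends to $x$, and put $r_i=|x_i-x|$. Along a subsequence, $(x,r_i)$ generates a tangent $v$, and $(x_i-x)/r_i\to y\in F\cap\bS^n$. As $y$ is smooth, $W_v(y,s)<\theta_0$ for some $s>0$. So $w(x_i,sr_i)<\theta_0$ for large $i$, contrary to Proposition \ref{p:reg}.
\end{proof}

\section{The proof of Theorem \ref{t:3d}}

Let $n=2$ and $x\in\Sigma\cap\partial_*\Omega$. (Lemma \ref{l:k}, and hence Proposition \ref{p:isolated}, holds with $k=n-2=0$ for every $\Omega$.) By that proposition, $x$ is isolated in $\Sigma$, and the tangents at $x$ form a compact family of nonflat cones with density less than $1$. By Lemma \ref{l:3d}, the link $F\cap\bS^2$ of each of them has at least two components.

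There is $\tau>0$ such that distinct components of any one of these links are at distance at least $\tau$. Otherwise there are tangents $v_j\to v$ and points $a_j,b_j$ in different components of the link of $v_j$, both tending to a point $y$ of the link of $v$. Since $y$ is smooth, Lemma \ref{l:visc} and De Silva's theorem apply to $v_j$ in a small ball of fixed radius around $a_j$, for large $j$. So $a_j$ and $b_j$ are joined by a path in $F_j\setminus\{0\}$. Its radial projection joins them in the link, a contradiction.

Let $A_j=\{y\in\pom:2^{-j-1}\leq|y-x|\leq2^{-j}\}$ and $P(y)=(y-x)/|y-x|$. By compactness, for every large $j$ there is a link $\Gamma_j$ of a tangent at $x$ that is within Hausdorff distance $\tau/20$ of both $P(A_j)$ and $P(A_{j+1})$. In particular, $\Gamma_j$ and $\Gamma_{j+1}$ are within distance $\tau/10$. By connectedness and the choice of $\tau$, each component of one lies in the $\tau/10$-neighborhood of exactly one component of the other, and this defines a bijection. Label the components of all the $\Gamma_j$ by $1,\dots,m$, consistently with these bijections. Here $m\geq2$.

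Give $y\in A_j\cup A_{j+1}$ the label of the component of $\Gamma_j$ nearest to $P(y)$. This does not depend on the choice of $j$. It defines a locally constant function on a punctured neighborhood of $x$ in $\pom$, which takes all $m$ values on each $A_j$. So $x$ is a local cut point.

Condition (a) is equivalent to $\Sigma=\varnothing$. Thus we have shown that (c) implies (a). Proposition \ref{p:reg} shows that (a) implies (b). Finally, (b) implies (c) because a punctured disk is connected. \qed

\section{The proof of Theorem \ref{t:dim}}\label{s:dim}

Part (a) follows from Proposition \ref{p:reg}. For $m\geq1$, let
\[
E_m=\{x\in\Sigma:\ w(x,r)\leq1-1/m\ \text{ for all }r<1/m\}.
\]
Suppose that $\Omega^c$ has lower density $c>0$ at $x\in\Sigma$. Every tangent at $x$ satisfies $\fint_{B(0,s)}\chi\leq1-c$ for all $s$, and so $W_v(\infty)\leq1-c$. Thus $x\in E_m$ for some $m$. If $\Omega$ has exterior corkscrews, then $W_v(\infty)\leq1-c$ for all $v\in\BB$ with a fixed $c>0$, and so $\Sigma=E_m$ for some $m$.

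Consider (c) with $n=2$. Then $k=-1$, so all cones in $\BB$ are flat by Lemma \ref{l:k}. Hence every $v\in\BB$ has $W_v(\infty)=1/2$ and is flat. By \eqref{e:normal}, $\vec n\in\VMO(\sigma)$. For $n=3$ we have $k=0$, and Proposition \ref{p:isolated} shows that the closed set $\Sigma$ is locally finite. The remaining statements follow from the next lemma. Its proof adapts the counting argument of Cheeger and Naber \cite{CN}; here the number of bad scales is not bounded, but they have density zero.

\begin{lemma}
If $k\geq0$, every bounded set $E\subset E_m$ has upper Minkowski dimension at most $k$.
\end{lemma}

\begin{proof}
Fix $\gamma\in(0,1/2)$. For an integer $L\geq1$, say that $x$ is \emph{pinched} at scale $r$ if
\[
w(x,\gamma^{-L}r)-w(x,\gamma^Lr)\leq1/L.
\]
We claim that, for some $L$ and all small $r$, the points of $E$ that lie in a given ball of radius $r$ and are pinched at scale $r$ are within distance $\gamma r$ of a $k$-plane.

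Suppose not. For each $L$ we can then find an arbitrarily small $r_L$ and pinched points $x_L^0,\dots,x_L^{k+1}\in E$ in a ball of radius $r_L$, each at distance at least $\gamma r_L$ from the affine span of the preceding ones. By compactness, \eqref{e:weiss} and \eqref{e:wconv}, we may take $r_L<1/L$ so small that
\[
w(x,s)\leq w(x,t)+1/L\qquad\text{for }x\in\pom,\ \ \gamma^Lr_L\leq s\leq t\leq\gamma^{-L}r_L.
\]
Then each $w(x_L^l,\cdot)$ oscillates by at most $3/L$ on this range of scales. A blow-up $v$ along $(x_L^0,r_L)$ is therefore homogeneous about $k+2$ affinely independent points $0=y^0,\dots,y^{k+1}$. Subtracting the identities $\nabla v\cdot(z-y^l)=v$ shows that $v$ is invariant along their span. Its density lies in $[\theta_0,1-1/m]$, by Proposition \ref{p:reg} and the definition of $E_m$. This contradicts Lemma \ref{l:k} and proves the claim.

Fix this $L$ and a large $j_0$. For $x\in E$, let $I_N(x)$ be the set of $j\in[j_0,N)$ such that $x$ is not pinched at scale $\gamma^j$. The differences $w(x,\gamma^{j-L})-w(x,\gamma^{j+L})$ are at least $-\ve_j$, where $0\leq\ve_j\to0$ does not depend on $x$. Their sum over $j_0\leq j<N$ telescopes and is at most $CL$. Hence
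\[
\#I_N(x)\leq b_N:=CL^2+L\sum_{j_0\leq j<N}\ve_j=o(N).
\]

Fix a set $I$, and cover $\{x\in E:I_N(x)=I\}$ by balls of radius $\gamma^j$, inductively in $j$. If $j\notin I$, the claim lets us replace each ball by $C\gamma^{-k}$ balls of radius $\gamma^{j+1}$, where $C=C(n)$. If $j\in I$, we use $C\gamma^{-n-1}$ balls. There are at most $2^N$ sets $I$. So $E$ is covered by at most
\[
C_{E,\gamma}\,(2C\gamma^{-k})^N\gamma^{-(n+1)b_N}
\]
balls of radius $\gamma^N$. Its upper Minkowski dimension is thus at most $k+\log(2C)/\log(1/\gamma)$. Let $\gamma\to0$.
\end{proof}

\begin{rem}\label{r:null}
In general $\Sigma$ can have dimension $n$. Let $Z\subset\{|x'|\leq1/2\}\subset\R^n$ be any compact null set. Let $\varphi\geq0$ be smooth, with zero set $Z$, and equal to $1$ for $|x'|\geq3/4$. Let $\Omega$ be the complement of $\{|x'|\leq1,\ |x_{n+1}|\leq\varphi(x')\sqrt{1-|x'|^2}\}$, and let $u$ be one minus the capacitary potential of this set. Then $u$ is even in $x_{n+1}$ and smooth up to the boundary from each side. So $h$ agrees a.e.\ with a positive continuous function. Since $\Omega$ has density $1$ on $Z\times\{0\}$, this set is $\Sigma$.
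\end{rem}

\section{Counterexample for Jordan domains in $\R^3$}

We prove Theorem \ref{t:ex}. The complement of our domain is a thin sheet that is pinched at the origin and slit along a ray. The slit removes the local cut point. Its cross section is a slowly varying multiple of the domain
\[
H=\{(z_2,z_3):|z_2|<\pi/2+\cosh z_3\}
\]
of Hauswirth, H\'elein and Pacard \cite{HHP}.

\begin{lemma}\label{l:hhp}
Let $v$ be positive and harmonic in $\R\times H$, zero on the boundary, and even in $z_3$. Then $|\nabla v|$ is constant on the boundary.
\end{lemma}

\begin{proof}
Put $R(z)=1+|(z_2,z_3)|$. Near a boundary point $z$, at scale $cR(z)$, the adjacent component of the domain is the region on one side of a smooth graph with scale invariant bounds. The harmonic function $\partial_1v$ vanishes on the boundary. So Harnack's inequality, Hopf's lemma and Schauder estimates give
\begin{equation}\label{e:decay}
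|\partial_1v|\lesssim v/R\quad\text{in }\R\times H.
\end{equation}

Suppose that $\beta=\sup\partial_1v/v>0$. Along a maximizing sequence $R$ is bounded. Translate in $z_1$, normalize, and pass to a limit $\tilde v$. The ratio $\partial_1\tilde v/\tilde v$ is continuous up to the boundary and attains its maximum $\beta$. Thus the harmonic function $\beta\tilde v-\partial_1\tilde v\geq0$ has an interior zero, or has zero normal derivative at a boundary point. It therefore vanishes identically, which contradicts \eqref{e:decay} for $\tilde v$. So $\partial_1v\leq0$, and reflecting in $z_1$ gives $\partial_1v=0$.

The map $z_3+iz_2=\zeta+\sinh\zeta$ is conformal from the strip $|\operatorname{Im}\zeta|<\pi/2$ onto $H$. The positive harmonic functions in the strip that vanish on its boundary are combinations of $\operatorname{Re}e^{\pm\zeta}$. By evenness, $v=c\operatorname{Re}\cosh\zeta$. On the boundary, $|\nabla v|=c\,|\sinh\zeta|/|1+\cosh\zeta|=c$.
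\end{proof}

\subsection{The domain}
Write $x=(x',x_3)$ and $x'=(r\cos\vartheta,r\sin\vartheta)$, with $0\leq\vartheta\leq2\pi$. Put
\[
a=r^2,\qquad\rho=2r\sin(\vartheta/2).
\]
The function $\rho$ is $2$-Lipschitz and comparable to the distance from $x'$ to the ray $\ell=\{\vartheta=0\}$. The set $A=\{\rho\geq(1+\pi/2)a\}$ is a closed Jordan region with $0\in\partial A$. On $A$ define
\[
\phi=a\arccosh(\rho/a-\pi/2),\qquad\phi(0)=0.
\]
Let $K=\{x:x'\in A,\ |x_3|\leq\phi(x')\}$ and $\Omega=\R^3\setminus K$. Since $\cosh t\geq\max(t,t^2/2)$,
\begin{equation}\label{e:phi}
\phi\leq\rho,\qquad\phi\leq\sqrt{2a\rho}\leq2r^{3/2}.
\end{equation}
So $K$ has Lebesgue density $0$ at the origin.

The function $\phi$ is continuous, positive inside $A$, and zero on $\partial A$. Hence $\partial K$ is homeomorphic to $\bS^2$. Away from the origin it is the zero set of $\rho/a-\pi/2-\cosh(x_3/a)$. This function has nonzero $x_3$-derivative where $x_3\neq0$, and nonzero $r$-derivative where $x_3=0$. So $\partial K\setminus\{0\}$ is smooth. Where $\rho\geq3a$, differentiation gives
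\begin{equation}\label{e:dphi}
|\nabla^j\phi|\lesssim_j\rho^{1-j}\big(r\log(2/r)+a/\rho\big),\qquad j\geq1.
\end{equation}

Let $x_i\in\partial K\setminus\{0\}$ tend to $0$, and denote by $r_i,a_i,\rho_i$ the values of $r,a,\rho$ at $x_i'$. Let $s_i\to0$ with $s_i\geq\rho_i$. After passing to a subsequence, there are two cases.

\smallskip
\noindent\textbf{Case 1:} $s_i/a_i$ is bounded. Use the coordinates $x=(r_i,0,0)+a_iz$, in which $x_i$ stays bounded. Then $a/a_i\to1$ and $\rho/a_i\to|z_2|$. So $\Omega$ converges smoothly to $\R\times H$ on compact sets.

\smallskip
\noindent\textbf{Case 2:} $s_i/a_i\to\infty$. Use the coordinates $x=(x_i',0)+s_iz$. For bounded $z$ we have $a\leq2a_i+2s_i^2|z|^2=o(s_i)$ and $\rho\lesssim s_i$. So $\phi=o(s_i)$ by \eqref{e:phi}. We may assume that the rescaled rays $\ell$ converge to a line or half-line $\ell_\infty$. By \eqref{e:dphi}, away from $\ell_\infty$ the boundary consists of two graphs that converge smoothly to $\{z_3=0\}$.

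\smallskip
We now check AD-regularity, which is an issue only near $0$. Suppose that $\sigma(B(x_i,t_i))/t_i^2\to0$, with $x_i\to0$ and $t_i\to0$; we may take $x_i\neq0$. With $s_i=\max(t_i,\rho_i)$, both cases give a contradiction. This proves the lower bound.

For the upper bound, the part of $\partial K$ where $\rho\geq3a$ consists of two graphs with bounded gradient, by \eqref{e:dphi}. On the remaining part, $|x_3|\leq a$ and $\rho=a(\pi/2+\cosh(x_3/a))$. The right side has gradient $O(r)$ in $x'$ and $O(1)$ in $x_3$, while $|\partial_2\rho|\to1$ as $r\to0$. So near $0$ this part consists of two graphs over the $x_1x_3$-plane with bounded gradient. The upper bound follows, and $\Omega$ is Ahlfors regular.

\subsection{The Poisson kernel}
Let $u$ be one minus the capacitary potential of $K$. It is a Green function with pole at infinity, and it is even in $x_3$. Since $u$ is bounded, $\omega$ has no atom at $0$. So $\omega=h\sigma$, where $h=|\nabla u|$ is smooth and positive on $\partial K\setminus\{0\}$.

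Moreover, $u$ is nondecreasing in $|x_3|$. Indeed, for $t>0$, the function $u(x',2t-x_3)-u(x',x_3)$ is subharmonic in $\Omega\cap\{x_3>t\}$ and vanishes on the boundary and at infinity.

Put $m(x',t)=u(x',t)/t$ for $t\geq2\rho(x')$. In Case 1, Harnack's inequality and boundary estimates show that suitable multiples of $u$ converge, along a subsequence and smoothly up to the boundary, to a function as in Lemma \ref{l:hhp}. Hence there are $c_i\approx m(x_i',2s_i)$ such that $h/c_i\to1$ uniformly on $\partial K\cap B(x_i,s_i)$.

In Case 2, the functions $u/u(x_i',2s_i)$ are locally uniformly bounded in $z$, by Harnack's inequality and the monotonicity in $|x_3|$. Any limit is positive and harmonic in $\{z_3>0\}$, locally bounded, and zero on $\{z_3=0\}\setminus\ell_\infty$. A line is removable for bounded harmonic functions, so the limit is $z_3/2$. The convergence is smooth up to the boundary away from $\ell_\infty$. Hence, with $c_i=m(x_i',2s_i)$, we have $h/c_i\to1$ uniformly on $\partial K\cap B(x_i,s_i)\cap\{\rho\geq\ve s_i\}$, for each $\ve>0$.

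Taking $s_i=\rho_i$ in the two cases shows that $h(y)\approx m(y',2\rho(y'))$ for $y\in\partial K\setminus\{0\}$ near $0$. By \eqref{e:phi}, $\Omega$ contains the Lipschitz domain $\{x_3>\rho(x')\}$. Harnack chains in this domain give, in Case 2,
\[
\big|\log(h(y)/c_i)\big|\lesssim\log\big(6s_i/\rho(y')\big)\qquad\text{for }y\in\partial K\cap B(x_i,s_i),\ y\neq0.
\]
The set $\partial K\cap B(x_i,s_i)\cap\{\rho<\ve s_i\}$ is covered by $C/\ve$ balls of radius $\ve s_i$, by \eqref{e:phi}. So its measure is at most $C\ve s_i^2$. Together with the uniform convergence away from the ray, this yields
\begin{equation}\label{e:mean}
\fint_{B(x_i,s_i)}|\log(h/c_i)|^2\,d\sigma\to0.
\end{equation}

Now take any balls $B(x_i,t_i)$ centered on $\partial K$, with $t_i\to0$. We show that the mean oscillation of $\log h$ on them tends to $0$ along a subsequence. By smoothness away from $0$ and by doubling, we may assume that $0\neq x_i\to0$. Put $s_i=\max(t_i,\rho_i)$. In Case 1, and in Case 2 with $t_i\leq\rho_i/4$, we have $h/c_i\to1$ uniformly on the ball. Otherwise $t_i\approx s_i$ and \eqref{e:mean} applies. Thus $\log h\in\VMO(\sigma)$.

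Finally, apply an inversion centered at an interior point $p$ of $K$. The image of $\Omega\cup\{\infty\}$ is a bounded domain, and the Kelvin transform of $u$ is a multiple of its Green function with pole $p$. The inversion is a smooth diffeomorphism near $\partial K$, and it changes the Poisson kernel by a smooth positive factor. So the new domain is Ahlfors regular, the logarithm of its Poisson kernel is in $\VMO$, and its boundary is a topological sphere that is smooth except at the image of $0$. At that point the domain has density $1$. By Proposition \ref{p:reg}, the normal is not in $\VMO$. \qed

\end{document}
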